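\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\widehat{\mathfrak n}}
\newcommand{\fL}{\mathfrak L}
\newcommand{\bk}{\mathbf k}
\newcommand{\bl}{\mathbf l}
\newcommand{\bm}{\mathbf m}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Bethe algebras of affine ADE type]{Bethe algebras of affine ADE shuffle algebras and commuting elliptic difference operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

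\begin{abstract}
We study the elliptic Bethe algebra $\B$ attached to an affine Dynkin diagram of type ADE with $r+1$ nodes. We show that for generic parameters $\B$ is a commutative polynomial algebra with $r+1$ generators of each positive imaginary weight. For every $n$, the algebra $\B$ acts by difference operators in $nh$ variables, where $h$ is the Coxeter number. We prove that the image contains $nh$ algebraically independent operators. This establishes the quantum integrability of the elliptic Coulomb branch systems of the affine quivers of types $D$ and $E$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a simply laced simple Lie algebra of rank $r$ and Coxeter number $h$. Let $\delta$ be the minimal imaginary root of its affine Dynkin diagram. Nekrasov and Pestun \cite{NP} showed that the gauge theory given by this diagram and the dimension vector $n\delta$ is governed by a classical integrable system on a moduli space of instantons.

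The corresponding quantum problem can be stated in elementary terms. The Coulomb branch of the quiver is quantized by difference operators in $nh$ variables, which form the image of a shuffle algebra, see \cite{BFN}, \cite{T}, and \cite{FMP} for elliptic Coulomb branches. One asks for $nh$ independent commuting operators of this kind, with coefficients built from theta functions. For the quiver with one loop the answer is the Ruijsenaars system \cite{R}. In this paper we solve the problem for the affine quivers of types $A_r$ $(r\ge2)$, $D_r$ and $E_r$, for all $n$ and generic parameters.

In type $A$ much is known. The commutative subalgebras of the shuffle algebra were found in \cite{FHHSY} for the one loop quiver and in \cite{FT} for cyclic quivers. Their generators are given by product formulas. The trigonometric Hamiltonians of cyclic quivers are studied in \cite{AHK}.

In types $D$ and $E$ the quantization was described in \cite{NPS} in terms of $q$-characters and Bethe equations. Operators of van Diejen type related to the $D$ series appear in \cite{NNR}. Jimbo and Kojima \cite{JK1}, \cite{JK2} constructed integrals of motion of deformed $W$-algebras from theta functions of level one, and proved their commutativity in types $A$ and $D$. Level one theta functions also give elements of our algebra, see Example \ref{ex}. However, in types $D$ and $E$ they produce at most $4n$ Hamiltonians. For $E_8$ they produce $n$ Hamiltonians out of the required $30n$. We know of no complete family in these types, and of no earlier description of the Bethe algebra.

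We define the Bethe algebra $\B$ by wheel conditions and quasi-periodicity. We prove that it is a commutative polynomial algebra with $r+1$ generators of each weight $N\delta$, Theorem \ref{main1}. We then prove that it provides the required $nh$ operators, Theorem \ref{main2}.

The plan of the proof is taken from the work of Feigin, Jimbo and Mukhin \cite{FJM} on $\mathfrak{gl}_{m|n}$, which develops \cite{FT}. In the trigonometric case the Bethe algebra is singled out by comparing the limits of a function as a group of its variables tends to $0$ and to $\infty$. Its size is estimated from above by a filtration and from below by traces. Fusion of variables reduces the rank. Since product formulas and string specializations are not sufficient outside type $A$, each step has to be changed.

First, we do not construct elliptic generators directly. We show that the comparison of the two limits already determines the elliptic algebra. Over $\C[[p]]$, where $p$ is the nome, the elliptic and the trigonometric Bethe algebras are isomorphic, see Proposition \ref{prop:rho}. The isomorphism is a projection of Harish-Chandra type. It rests on a two-step version of the slope factorization of Negu\c t \cite{N}, which we prove in the form we need.

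Second, we replace the Gordon filtration by the PBW filtration of a toroidal Lie algebra.

Third, we use fusion in the classical limit. A group of variables whose weight is the highest root is fused to one variable. This reduces a computation in type $\g$ to one with $2\times2$ matrices, and relates the Hamiltonians to the minimal nilpotent orbit.

We take the difference operators of Section \ref{sec:D} as the definition of the quantum system. We do not study their spectrum or compare it with \cite{NPS}, and we give no closed formulas for the Hamiltonians of higher level.

The text is organized as follows. Section \ref{sec:Sh} introduces the shuffle algebras and the difference operators. In Section \ref{sec:rho} we compare the elliptic and the trigonometric Bethe algebras. In Section \ref{sec:trig} we determine the latter. In Section \ref{sec:cl} we prove the independence of the classical Hamiltonians. The main theorems are deduced in Section \ref{sec:main}.

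\bigskip

\noindent{\it Notation.}\quad
The Lie algebra $\g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$ is of type $A_r$ $(r\ge2)$, $D_r$ or $E_r$. Its highest root is $\tilde\alpha$, and $\mathsf G$ is the simply connected group. The affine Cartan matrix is $(c_{ij})_{i,j\in I}$, $I=\{0,\dots,r\}$. We set $Q_+=\bigoplus_{i\in I}\Z_{\ge0}\alpha_i$, $(\alpha_i,\alpha_j)=c_{ij}$ and $|\sum\gamma_i\alpha_i|=\sum\gamma_i$. Thus $(\delta,\alpha_i)=0$ and $|\delta|=h$. We fix an orientation of the affine diagram.

For $s=(s_i)_{i\in I}$ we write $s^\gamma=\prod s_i^{\gamma_i}$. The parameters run over
\[
\M=\{(p,v,s)\mid |p|<1,\ v\in\C^\times,\ s\in(\C^\times)^I,\ s^\delta=1\},
\]
and we set $q=v^2$. We call $s$ regular if $s^\beta\ne1$ for all real roots $\beta$. We denote by $\kappa$ an element of the maximal torus of $\mathsf G$ with $\alpha_i(\kappa)=s_i$, $1\le i\le r$. The word generic means outside a countable union of proper analytic subsets. We use
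\[
\theta(x)=(x;p)_\infty(p/x;p)_\infty,\qquad [x]=x^{-1/2}\theta(x)=-[x^{-1}],
\]
and define $b_N$ by $\sum_N b_Nt^N=\prod_{N\ge1}(1-t^N)^{-r-1}$.

\section{Shuffle algebras}\label{sec:Sh}

\subsection{Algebra $Sh$}
A set of variables of weight $\gamma\in Q_+$ is a family $x=(x_a)$ with colors $i_a\in I$, in which the color $i$ occurs $\gamma_i$ times. A function is called symmetric if it is symmetric in the variables of each color. We put $c_{ab}=c_{i_ai_b}$, and write $a\to b$ if there is an arrow $i_a\to i_b$.

The structure functions are
\[
\omega(x_a,x_b)=v^{c_{ab}}\frac{\theta(q^{-c_{ab}}x_a/x_b)}{\theta(x_a/x_b)}
=\frac{[q^{-c_{ab}}x_a/x_b]}{[x_a/x_b]}\,.
\]
For disjoint sets $x',x''$, let $\omega(x',x'')$ be the product of $\omega(x_a,x_b)$ over $x_a\in x'$, $x_b\in x''$. Symmetric meromorphic functions form an associative $Q_+$-graded algebra under the product
\begin{equation}\label{shfl}
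(F*G)(x)=\sum_{x=x'\sqcup x''}F(x')G(x'')\,\omega(x',x''),
\end{equation}
where $x'$, $x''$ have the weights of $F$, $G$ respectively.

We consider functions of the form
\begin{equation}\label{pole}
F(x)=\frac{f(x)}{\prod_{a\to b}\theta(x_a/x_b)}\,.
\end{equation}
Here $f$ is symmetric. It is holomorphic for $x_a\in\C^\times$ if $p\ne0$, and is a Laurent polynomial if $p=0$. The \emph{wheel conditions} are
\begin{equation}\label{wheel}
f=0\quad\text{if}\quad x_a=qx_c,\ \ x_b=q^{-1}x_c,\quad
\text{where } a\ne b,\ i_a=i_b,\ c_{ac}=-1.
\end{equation}
On this locus $\omega(x_c,x_a)$, $\omega(x_a,x_b)$ and $\omega(x_b,x_c)$ vanish. Hence the product preserves the wheel conditions, provided $\theta(q^2)\neq0$. It also preserves them for $v=1$, since then $\omega=1$, and a summand which separates the three variables has a vanishing factor $\theta$ in its numerator. Whenever we multiply functions satisfying \eqref{wheel}, we assume one of these two cases.

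For $p=0$ the functions \eqref{pole} form an algebra $\V$. Those which satisfy \eqref{wheel} form a subalgebra $Sh$.

\subsection{Bethe algebra}
Let $A$ be a subset of the variables. We denote by $F^A_0$ and $F^A_\infty$ the limits of $F$ when the variables in $A$ are multiplied by $\xi$, and $\xi\to0$ or $\xi\to\infty$ respectively. We set $s^A=s^{\wt A}$.

\begin{dfn}
Let $\Theta_N(p,s)$ be the space of functions \eqref{pole} of weight $N\delta$ with the following property. If $p\ne0$, then
\[
F(\dots,px_a,\dots)=s_{i_a}F(x)\quad\text{for all }a.
\]
If $p=0$, then for every $A$ both limits exist, and
\begin{equation}\label{limits}
F^A_0=s^AF^A_\infty.
\end{equation}
Let $\B_N(p,v,s)\subset\Theta_N(p,s)$ be the subspace given by the wheel conditions. We call $\B=\bigoplus_N\B_N$ the Bethe algebra.
\end{dfn}

Condition \eqref{limits} is the one used in \cite{FJM}. Multiplying all variables by the same number, we see that the elements of $\Theta_N$ are homogeneous of degree zero.

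\begin{lem}
The spaces $\bigoplus_N\Theta_N$ and $\B$ are closed under the product.
\end{lem}
\begin{proof}
Let $x',x''$ have weights in $\Z\delta$. Under $x_a\mapsto px_a$ the function $\omega(x',x'')$ is multiplied by $q^{(\alpha_{i_a},\wt x'')}$ or $q^{-(\wt x',\alpha_{i_a})}$, that is, by $1$. So the product has the required multipliers. By symmetry it has no pole at $x_a=x_b$ for $i_a=i_b$. Hence it has none at $x_a\in p^\Z x_b$.

Let $p=0$, and let $A$ meet $x',x''$ in sets of weights $\mu',\mu''$. The factors of $\omega(x',x'')$ which depend on $\xi$ tend to $v^{\pm((\mu',\wt x'')-(\wt x',\mu''))}=1$. Therefore \eqref{limits} is preserved.
\end{proof}

\begin{lem}\label{lem:bundle}
The spaces $\Theta_N(p,s)$, including those with $p=0$, form a holomorphic vector bundle on $\M$ generated by global sections.
\end{lem}
\begin{proof}
It suffices to prove this without the symmetry condition, and then to take invariants of the permutation group. Write $f=\sum f_\bm x^\bm$, where $\sum m_a=0$. For an integer vector $\bl$ put $l_{ab}=l_a-l_b$. Denoting by $1_A$ the indicator of $A$, set
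\[
L\bl=\sum_{a\to b}l_{ab}(1_{\{a\}}-1_{\{b\}}),\qquad
E(\bm,\bl)=\bm\cdot\bl+\sum_{a\to b}\binom{l_{ab}}2 .
\]
For $p\ne0$ the quasi-periodicity means that
\begin{equation}\label{rec}
f_{\bm+L\bl}=\chi(\bl)\,p^{E(\bm,\bl)}f_\bm,\qquad
\chi(\bl)=\prod_{a\to b}(-1)^{l_{ab}}\prod_as_{i_a}^{-l_a}.
\end{equation}
We have $E(\bm,\bl+\bl')=E(\bm,\bl)+E(\bm+L\bl,\bl')$. The graph on the variables is connected. So the image of $L$ has finite index in the lattice of exponents $\bm$, and the quadratic part of $E$ is positive definite modulo constant vectors $\bl$.

Call $\bm$ minimal if $E(\bm,\bl)\ge0$ for all $\bl$, and choose a minimal $\bm$ in each class modulo the image of $L$. The series
\[
\sum_{\bl\bmod\Z(1,\dots,1)}\chi(\bl)\,p^{E(\bm,\bl)}x^{\bm+L\bl}
\]
are holomorphic for $|p|<1$. They form a basis of solutions for $p\ne0$. At $p=0$ they form a basis of the space of Laurent polynomials which are supported on minimal vectors and satisfy \eqref{rec} whenever $E(\bm,\bl)=0$.

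We compare this with the definition for $p=0$. The limit $F_0^A$ exists if and only if $E(\bm,1_A)\ge0$ on the support of $f$. The limit $F^A_\infty$ equals $F_0^{A'}$, where $A'$ is the complement of $A$. Equation \eqref{limits} says that \eqref{rec} holds for $\bl=1_A$ whenever $E(\bm,1_A)=0$.

Up to a constant vector, any $\bl$ is $\sum_j1_{A_j}$ with $A_1\supset A_2\supset\cdots$. Then
\[
E(\bm,\bl)=\sum_jE(\bm,1_{A_j})+\sum_{j<k}1_{A_j}\cdot L1_{A_k},
\]
and the terms of the second sum are non-negative. So the limits exist exactly when the support consists of minimal vectors. If $\bm$ is minimal and $E(\bm,\bl)=0$, then all terms on the right vanish. In this case \eqref{rec} follows by applying the relations for $1_{A_1},1_{A_2},\dots$ in turn.
\end{proof}

The wheel conditions are linear equations on $\Theta_N$ with holomorphic coefficients. Hence $\dim\B_N$ attains its minimum on the complement $\M_N$ of a proper analytic subset of $\M$. By Cramer's rule, every element of $\B_N$ at a point of $\M_N$ is the value of a global section of $\Theta_N$ which satisfies \eqref{wheel} identically. The same applies when some of the parameters are fixed.

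\begin{example}\label{ex}
For variables of weight $N\delta$, set
\begin{equation}\label{GN}
G_N=\frac{\prod_{a\ne b,\ i_a=i_b}[q^2x_a/x_b]}{\prod_{a\to b}[x_a/x_b]}\,.
\end{equation}
The square roots cancel since $(\delta,\alpha_i)=0$, and the wheel conditions hold. Let $\beta$ run over a coset of the root lattice of $\g$ in the weight lattice, and put $(\beta,\alpha_0)=-(\beta,\tilde\alpha)$. Then for $p\neq0$
\[
G_N\cdot\sum_\beta p^{(\beta,\beta)/2}\beta(\kappa)^{-1}\prod_ax_a^{(\beta,\alpha_{i_a})}\in\B_N .
\]
These are the elements of level one. In types $D$ and $E$ there are at most four of them for each $N$.\qed
\end{example}

\subsection{Difference operators}\label{sec:D}
Let $z=(z_a)$ be a set of variables of weight $n\delta$. There are $nh$ of them. Let $T_a$ be the shift $z_a\mapsto q^2z_a$, acting on functions of the $z_b^{1/2}$. We regard the $T_a$ as formal symbols, so that for $v=1$ the algebra of difference operators becomes a commutative polynomial ring in the $T_a$. Set
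\[
Y_a=\frac{\prod_{b:\,a\to b}[qz_a/z_b]}{\prod_{b\ne a,\ i_b=i_a}[z_a/z_b]}\;T_a .
\]
The oddness of $[x]$ gives
\begin{equation}\label{YY}
\omega(z_a,z_b)^{-1}Y_aY_b=\omega(z_b,z_a)^{-1}Y_bY_a,\qquad a\ne b.
\end{equation}

Let $\bk=(k_a)$ be non-negative integers. Choose a word $a_1\dots a_m$ which contains each $a$ exactly $k_a$ times. If $a_l$ is the $j$-th occurrence of $a$, put $x_l=q^{2(j-1)}z_a$. Set
\[
x^{(\bk)}=(x_1,\dots,x_m),\qquad
Y^{(\bk)}=\prod_{l<l'}\omega(x_l,x_{l'})^{-1}\cdot Y_{a_1}\cdots Y_{a_m}.
\]
By \eqref{YY}, $Y^{(\bk)}$ does not depend on the word. For $F$ as in \eqref{pole}, define the difference operator
\[
D_n(F)=\sum_{\bk:\ \sum k_a\alpha_{i_a}=\wt F}F(x^{(\bk)})\,Y^{(\bk)}.
\]
This is the elliptic form of the maps in \cite{BFN}, \cite{T}. It makes sense when $\theta(q^{2j})\neq0$ for $j\neq0$.

\begin{lem}\label{lem:D}
We have $D_n(F*G)=D_n(F)D_n(G)$. The map $D_n$ extends holomorphically to $v=1$, where
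\begin{equation}\label{Dcl}
D_n(F)=\sum_\bk F(z^\bk)\prod_a\frac{Y_a^{k_a}}{k_a!}\,.
\end{equation}
Here $z^\bk$ is the list in which $z_a$ is repeated $k_a$ times.
\end{lem}
\begin{proof}
For variables of the same color, $\omega(q^2y,y)=0$. Hence in $(F*G)(x^{(\bk)})$ only those summands survive in which $F$ receives an initial segment of each string. They correspond to decompositions $\bk=\bk'+\bk''$. For such a summand, compute $Y^{(\bk)}$ from a word for $\bk'$ followed by a word for $\bk''$. The factors $\omega$ between the two parts cancel against those in \eqref{shfl}. This proves the first statement.

As $v\to1$, the factor $\omega(x_l,x_{l'})$ tends to $1$ for different strings, and to $(j+1)/j$ for two points at distance $j$ in one string. The product over a string of length $k$ is $k!$.
\end{proof}

\section{Projection homomorphism}\label{sec:rho}

In this section $v$ and $s$ are fixed and $q^2\ne1$. The symbols $*$ and $\omega$ refer to $p=0$. The elliptic versions are written $*_p$ and $\omega_p$.

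\subsection{Coproduct}
Let $\V_{\gamma,d}\subset\V$ consist of the functions of weight $\gamma$ which are homogeneous of degree $d$. For $F$ of weight $\gamma$, split the variables into sets $x',x''$ of weights $\mu,\gamma-\mu$, and expand in the region $|x'|\ll|x''|$:
\[
\frac{F(x',x'')}{\omega(x',x'')}=\sum_d\Delta^d_\mu F,\qquad
\Delta_\mu^dF\in\V_{\mu,d}\otimes\V_{\gamma-\mu}.
\]
The index $d$ is bounded below. Clearly $\Delta^d_\mu Sh\subset Sh\otimes Sh$. Expanding in three groups of variables we obtain
\begin{equation}\label{coass}
(\Delta^d_\mu\otimes1)\Delta^{d+e}_{\mu+\nu}=(1\otimes\Delta^e_\nu)\Delta^d_\mu .
\end{equation}
Write $\Delta=\sum\Delta^d_\mu$ and $\Delta F=\sum F_1\otimes F_2$. From \eqref{shfl},
\begin{equation}\label{mult}
\Delta(F*G)=\sum\ \frac{\omega(x_{F_2},x_{G_1})}{\omega(x_{G_1},x_{F_2})}\cdot(F_1*G_1)\otimes(F_2*G_2).
\end{equation}
Here the ratio is expanded for $|x_{G_1}|\ll|x_{F_2}|$ and multiplies $G_1$ and $F_2$ before the products are taken. Its leading term is $q^{-(\wt F_2,\wt G_1)}$. The other terms raise the degree of $G_1$.

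\subsection{Factorization}
Let $\V^+$ be the space of all $F$ such that $\Delta_\mu^dF=0$ for all $\mu$ and all $d<0$. Let $\V^-$ be spanned by the elements $F\in\V_{\gamma,e}$ such that $\Delta^d_\mu F=0$ for all $\mu\ne\gamma$ and $d\le e$. By \eqref{mult} both are subalgebras. The homogeneous elements of $\V^+$ have degree $\ge0$, and those of $\V^-$ of non-zero weight have degree $<0$.

\begin{lem}\label{lem:fact}
The multiplication $\V^-\otimes\V^+\to\V$ is bijective.
\end{lem}
\begin{proof}
Order the pairs $(d,|\mu|)$ lexicographically. For homogeneous $F\ne0$, call leading those non-zero components $\Delta^d_\mu F$ for which $(d,|\mu|)$ is minimal. This pair is at most $(0,0)$, with equality if and only if $F\in\V^+$. By \eqref{coass} and minimality, the leading components belong to $\V^-\otimes\V^+$.

Conversely, let $A\in\V^-_{\mu,d}$ and $B\in\V^+$ be non-zero. By \eqref{mult}, $A*B$ has a single leading component, namely $\Delta^d_\mu(A*B)=A\otimes B$. This proves the injectivity. Subtracting from $F$ the images of its leading components under multiplication, we either get zero or increase the minimal pair. After finitely many steps we arrive at an element of $\V^+$. This proves the surjectivity.
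\end{proof}

Let $\V_{\bullet,d}=\bigoplus_\gamma\V_{\gamma,d}$ and $\V^0=\V^+\cap\V_{\bullet,0}$. Thus $\V^0$ consists of the functions for which all the limits $F^A_0$, $F^A_\infty$ exist. Its weight spaces are finite dimensional and do not depend on $v$. By \eqref{coass}, $\Delta^0_\mu\V^0\subset\V^0\otimes\V^0$. If $\tau$ denotes the exchange of tensor factors, then \eqref{limits} reads
\begin{equation}\label{cocomm}
\Delta_\mu^0F=s^\mu\,\tau\Delta^0_{N\delta-\mu}F .
\end{equation}
Define
\[
J=\sum_{d>0}\V_{\bullet,-d}*\V_{\bullet,d}.
\]
It is a two-sided ideal of $\V_{\bullet,0}$.

\begin{lem}\label{lem:pi}
We have $\V_{\bullet,0}=\V^0\oplus J$. The projection $\pi:\V_{\bullet,0}\to\V^0$ has the following properties.
\begin{enumerate}
\item[(i)] It is a homomorphism of algebras.
\item[(ii)] $\Delta^0_\mu\pi=(\pi\otimes\pi)\Delta^0_\mu$.
\item[(iii)] If $\Delta^d_\mu F\in Sh\otimes Sh$ for all $\mu$ and all $d<0$, then $F-\pi F\in Sh$.
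\end{enumerate}
\end{lem}
\begin{proof}
Let $\V^-_*$ be the part of $\V^-$ of non-zero weight. By Lemma \ref{lem:fact}, $\V^-_**\V^+$ is a right ideal complementary to $\V^+$, and it contains all elements of negative degree. So its degree zero part is $J$. This gives the decomposition and (i).

Statement (ii) is clear on $\V^0$. Let $F=A*B$ with $\deg B=-\deg A>0$. In each term of \eqref{mult} which contributes to $\Delta_\mu^0F$, both tensor factors have degree zero, and the degrees of $B_1$ and $B_2$ add up to a positive number. One of these two degrees is positive, so one of the factors lies in $J$.

For (iii), use the subtraction procedure in the proof of Lemma \ref{lem:fact}. The leading components lie in $Sh\otimes Sh$. Hence we subtract an element of $J\cap Sh$, and the hypothesis remains true for the difference.
\end{proof}

\subsection{The map $\rho$}
Let $\widehat\Theta_N\subset\V_{N\delta,0}[[p]]$ be the $\C[[p]]$-span of the Taylor expansions of holomorphic sections of $\Theta_N$. By Lemma \ref{lem:bundle} it is a free module whose reduction modulo $p$ is $\Theta_N(0,s)$. Let $\widehat\B_N\subset\widehat\Theta_N$ be the submodule given by the wheel conditions. Put
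\[
\Phi_{ab}(z)=\frac{(pq^{-c_{ab}}z;p)_\infty}{(pz;p)_\infty},\qquad
\widetilde F=\frac{F}{\prod_{a\ne b}\Phi_{ab}(x_a/x_b)},\qquad
\rho(F)=\pi(\widetilde F).
\]

\begin{prop}\label{prop:rho}
The map $\rho$ is an isomorphism of graded algebras
\[
\Bigl(\bigoplus_N\widehat\B_N,\ *_p\Bigr)\longrightarrow\Bigl(\bigoplus_N\B_N(0,v,s)[[p]],\ *\Bigr).
\]
\end{prop}
\begin{proof}
Let $z=x_a/x_b$ and $c=c_{ab}$. We have
\[
\frac{\omega_p(x_a,x_b)}{\Phi_{ab}(z)\Phi_{ab}(z^{-1})}
=\omega(x_a,x_b)\,\frac{(pq^{c}z^{-1};p)_\infty}{(pq^{-c}z^{-1};p)_\infty}\,.
\]
The last fraction is $1$ plus negative powers of $z$. Therefore $\widetilde{F*_pG}-\widetilde F*\widetilde G\in J[[p]]$, and $\rho$ is multiplicative by Lemma \ref{lem:pi} (i).

Next we claim that for $F\in\widehat\Theta_N$ and $\mu+\nu=N\delta$,
\begin{equation}\label{fe}
\Delta^d_\mu\widetilde F=s^\mu p^{-d}\,\tau\Delta_\nu^{-d}\widetilde F .
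\end{equation}
By linearity we may assume that $F$ is a holomorphic section. The function
\[
\omega(x_a,x_b)\Phi_{ab}(z)\Phi_{ab}(z^{-1})
=v^c\,\frac{(q^{-c}z;p)_\infty(pq^{-c}/z;p)_\infty}{(z;p)_\infty(p/z;p)_\infty}
\]
is invariant under $z\mapsto p/z$. Consequently $K_\mu(x',x'')=\widetilde F(x',x'')/\omega(x',x'')$ satisfies
\[
K_\nu(px'',x')=s^\nu K_\mu(x',x'').
\]
Fix generic $x',x''$. There is a constant $C$ such that, for small $p$, the function $K_\mu(\xi x',x'')$ is holomorphic in the annulus $C|p|<|\xi|<C^{-1}$. Its Laurent coefficients there are the $\Delta_\mu^d\widetilde F$. The same holds for $K_\nu$. Since $K_\nu$ is homogeneous of degree zero, we have $K_\nu(p\xi^{-1}x'',x')=s^\nu K_\mu(\xi x',x'')$. Comparing the coefficients of $\xi^d$ and using $s^\nu=s^{-\mu}$, we obtain \eqref{fe}.

Take $d=0$ in \eqref{fe} and apply Lemma \ref{lem:pi} (ii). We find that $\rho(F)$ satisfies \eqref{cocomm}, so $\rho$ maps $\widehat\Theta_N$ to $\Theta_N(0,s)[[p]]$. Modulo $p$ it is the identity. Hence it is bijective.

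It remains to compare the wheel conditions. Write $\widetilde F=\sum_{m\ge0}p^mF_m$. Then $F\in\widehat\B_N$ if and only if all $F_m$ lie in $Sh$. In that case $\pi F_m\in Sh$ by Lemma \ref{lem:pi} (iii). Conversely, let all $\pi F_m$ lie in $Sh$, and suppose that $F_0,\dots,F_{m-1}\in Sh$. For $d<0$, equation \eqref{fe} gives
\[
\Delta^d_\mu F_m=s^\mu\,\tau\Delta^{-d}_\nu F_{m+d}\in Sh\otimes Sh,
\]
where $F_j=0$ for $j<0$. By Lemma \ref{lem:pi} (iii), $F_m\in Sh$. The induction on $m$ completes the proof.
\end{proof}

\begin{cor}\label{cor:lift}
For all $p$ outside a discrete subset of the unit disc,
\[
\dim\B_N(p,v,s)=\dim\B_N(0,v,s).
\]
If $\B(0,v,s)$ is commutative, then so is $\B(p,v,s)$ for all but countably many $p$.
\end{cor}
\begin{proof}
The rank of the wheel equations over $\C((p))$ equals their rank outside a discrete set of values of $p$. For the remaining $p$, the space $\B_N$ is spanned by values of holomorphic sections whose Taylor series lie in $\widehat\B_N$. The commutator of two such sections has zero Taylor series.
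\end{proof}

\section{Trigonometric Bethe algebra}\label{sec:trig}

In this section $p=0$. We set $Sh^0=Sh\cap\V^0$ and $\Delta^0=\sum_\mu\Delta^0_\mu$. An element $F\in Sh^0$ is called primitive if $\Delta^0F=F\otimes1+1\otimes F$.

\subsection{Upper estimate}
Let $\fL$ be the Lie algebra generated by the coefficients of $e_i(x)=\sum_{k\in\Z}e_{i,k}x^k$, $i\in I$, with the relations
\begin{align*}
&[e_i(x),e_j(y)]=0&&(c_{ij}\ge0),\\
&(x-y)[e_i(x),e_j(y)]=0,\quad[e_i(x_1),[e_i(x_2),e_j(y)]]=0&&(c_{ij}=-1).
\end{align*}
It is graded by weight and degree, with $e_{i,k}\in\fL_{\alpha_i,k}$. Enriquez \cite{E}, building on \cite{MRY}, identified $\fL$ with the positive part of the toroidal Lie algebra, that is, of the universal central extension of $\g[u^{\pm1},x^{\pm1}]$. We need the following consequence.

\begin{thm}[\cite{E}, \cite{MRY}]\label{thm:E}
The dimension of $\fL_{\gamma,d}$ is at most $1$ if $\gamma$ is a real root, and at most $r+1$ if $\gamma=N\delta$. For other $\gamma$ it is zero.\qed
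\end{thm}

\begin{lem}\label{lem:upper}
(i) Let $s$ be regular. Then $\B(0,1,s)$ embeds in a graded polynomial algebra with at most $r+1$ generators of each weight $N\delta$. In particular, $\dim\B_N(0,v,s)\le b_N$ for $v=1$, and for generic $(v,s)$.

(ii) Let $v$ be generic and $|\gamma|>1$. The space of primitive elements of weight $\gamma$ is zero if $\gamma\notin\Z\delta$, and has dimension at most $1$ otherwise.
\end{lem}
\begin{proof}
By semicontinuity it is enough to treat $v=1$. For $F\in Sh^0$, define a functional $\phi_F$ on words of the same weight by
\[
\phi_F\bigl(e_{i_1}(x_1)\cdots e_{i_m}(x_m)\bigr)=F(x_1,\dots,x_m),
\]
where $F$ is expanded for $|x_1|\ll\dots\ll|x_m|$. The quadratic relations are respected because of \eqref{pole}. The cubic relation produces two formal delta functions supported at $x_1=x_2=y$, where the numerator vanishes by \eqref{wheel}. So $\phi_F$ is a functional on $U(\fL)$. Since $\omega=1$, the map $F\mapsto\phi_F$ is an injective homomorphism to the convolution algebra $U(\fL)^*$.

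If $X$ has weight $\mu$ and degree $d$, then $\phi_F(XX')$ is computed from $\Delta^d_\mu F$. In particular it vanishes for $d<0$. Let $\fL^0=\bigoplus_\gamma\fL_{\gamma,0}$. Take a PBW basis in which the factors of negative degree come first. A monomial of total degree zero either lies in $U(\fL^0)$ or begins with such a factor. Hence $F$ is determined by the restriction of $\phi_F$ to $U(\fL^0)$.

Let $F\in\B$. By \eqref{cocomm}, $\phi_F(XX')=s^{\wt X}\phi_F(X'X)$ on $U(\fL^0)$. Suppose that $\phi_F$ vanishes on $U(\mathfrak a)$, where $\mathfrak a=\bigoplus_N\fL_{N\delta,0}$. We show by induction on $m$ that it vanishes on products $X_1\cdots X_m$ of homogeneous elements of $\fL^0$. By the induction hypothesis the value does not depend on the order of the factors. So we may assume that $\beta=\wt X_1$ is a real root. Moving $X_1$ to the end multiplies the value by $s^\beta\ne1$, and the value is zero. Thus $\B$ embeds in the graded dual of $U(\mathfrak a)$. This is a polynomial algebra of the size stated in (i).

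If $F$ is primitive, then $\phi_F$ vanishes on products in $U(\fL^0)$ of two elements of non-zero weight. So $F$ is determined by a functional on $\fL_{\gamma,0}/[\fL^0,\fL^0]_\gamma$. Let $\n$ be the positive nilpotent subalgebra of the affine Lie algebra. The map $\fL\to\n$, $e_{i,k}\mapsto e_i$, sends $[\fL^0,\fL^0]_\gamma$ onto $\n_\gamma$. The latter has dimension $1$ for a real root, and $r$ for $\gamma=N\delta$. Now (ii) follows from Theorem \ref{thm:E}.
\end{proof}

\subsection{Central elements}
Until the end of this section $v$ is transcendental, and is generic in the sense of Lemma \ref{lem:upper} (ii). By \eqref{mult}, $\Delta^0$ is a homomorphism $Sh^0\to Sh^0\otimes Sh^0$ for the product
\[
(F_1\otimes F_2)(G_1\otimes G_2)=q^{-(\wt F_2,\wt G_1)}\,(F_1*G_1)\otimes(F_2*G_2).
\]
The twist is trivial when $F_2$ or $G_1$ has weight in $\Z\delta$. Let $e_i\in Sh^0$ be the constant function $1$ of weight $\alpha_i$. It is primitive.

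Consider the functions \eqref{GN} at $p=0$. If the variables in a set $A$ of weight $\mu$ are multiplied by $\xi$, the order of $G_N$ at $\xi=0$ is $-(\mu,N\delta-\mu)/2=(\mu,\mu)/2$. This is positive unless $\mu\in\Z\delta$. For $\mu=M\delta$, the factors which depend on $\xi$ tend to $1$. Indeed, the monomials cancel because $(\delta,\alpha_i)=0$, and the signs cancel because $(\delta,\delta)=0$. Hence $G_N\in Sh^0$, and $G(t)=\sum_{N\ge0}G_Nt^N$ satisfies $\Delta^0G(t)=G(t)\otimes G(t)$. It follows that the coefficients of
\[
\sum_{N\ge1}P_Nt^N=tG'(t)*G(t)^{-1}
\]
are primitive. In particular $P_N\in\B_N(0,v,s)$ for all $s$.

\begin{lem}\label{lem:P}
The elements $P_N$ are non-zero. They commute with each other and with all $e_i$.
\end{lem}
\begin{proof}
We apply $D_1$. The function $G_N$ vanishes on any string of length two. Therefore $D_1(G_N)=0$ for $N\ge2$, and $D_1(G_1)$ is a non-zero multiple of $\prod_aT_a$. Hence $D_1(P_N)=(-1)^{N-1}D_1(G_1)^N\ne0$.

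The commutators $[e_i,P_N]$ and $[P_M,P_N]$ are primitive. By Lemma \ref{lem:upper} (ii), the first is zero, and the second is a multiple of $P_{M+N}$. Since the second is killed by $D_1$, it is zero too.
\end{proof}

Let $U^+$ be the positive part of the quantum affine algebra with parameter $q^{-1}$, with generators $E_i$. We use the following facts from \cite{L}. The twisted coproduct $\mathsf r$ of $U^+$, for which the $E_i$ are primitive, has the same twist as above. There is a non-degenerate symmetric form for which $\mathsf r$ is dual to the product. The primitive elements of $U^+$ are spanned by the $E_i$. The Serre expressions are primitive in the free algebra.

By the last fact and Lemma \ref{lem:upper} (ii), the $e_i$ satisfy the Serre relations. Together with Lemma \ref{lem:P} this gives a homomorphism
\[
\iota:\ U^+\otimes\C[P_1,P_2,\dots]\longrightarrow Sh^0,\qquad E_i\mapsto e_i,
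\]
which respects the coproducts. \emph{It is injective.} Indeed, an element of minimal weight in its kernel would be primitive. So it would be a multiple of some $E_i$ or $P_N$, and these have non-zero images.

\subsection{Transfer matrices}
\begin{prop}\label{prop:trig}
For a dense set of pairs $(v,s)$, the algebra $\B(0,v,s)$ is commutative and $\dim\B_N(0,v,s)=b_N$ for all $N$.
\end{prop}
\begin{proof}
Let $V$ be a finite dimensional module of type $1$ over the quantum affine algebra. Define $t_{V,N}\in U^+_{N\delta}$ by
\[
(t_{V,N},X)=\Tr_V(\kappa X),\qquad X\in U^+_{N\delta}.
\]
The trace vanishes on the other weight spaces of $U^+$. We have $\Tr_V(\kappa XX')=s^{\wt X}\Tr_V(\kappa X'X)$. By duality $\iota(t_{V,N})$ satisfies \eqref{cocomm}, so it lies in $\B_N$.

The coproduct of the quantum affine algebra on $U^+$ differs from $\mathsf r$ by the factors $K_\mu$, and $K_\delta$ acts as $1$. Hence $t_{V\otimes V'}=t_Vt_{V'}$ for the formal sums $t_V=\sum_Nt_{V,N}$. The Grothendieck ring of finite dimensional modules is commutative \cite{FR}. Shifting the spectral parameter of $V$ by $z$ multiplies $t_{V,N}$ by $z^N$. It follows that all $t_{V,N}$ commute.

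We estimate the dimension of the span $\mathcal T_N$ of the $t_{V,N}$. The algebra $U^+$ contains a polynomial subalgebra $\mathcal H$ with $r$ generators of each weight $k\delta$, which act as the Drinfeld generators $h_{i,k}$, $k>0$, see \cite{Be}. On the highest weight line of a simple module, $h_{i,k}$ acts by a fixed non-zero multiple of the $k$-th power sum of the inverse roots of the $i$-th Drinfeld polynomial. These polynomials are arbitrary \cite{CP}. So we can choose simple modules $V_1,\dots,V_m$ whose highest weight characters form a basis of $\mathcal H_{N\delta}^*$.

Let $X_1,\dots,X_m$ be a basis of $\mathcal H_{N\delta}$. Then $\det\bigl(\Tr_{V_j}(\kappa X_l)\bigr)$ is a Laurent polynomial in $\kappa$. Its highest coefficient is the determinant of the highest weight characters, which is not zero. Therefore $\dim\mathcal T_N\ge\dim\mathcal H_{N\delta}$ for generic $s$.

Since $\iota$ is injective, $\iota\bigl(\bigoplus_N\mathcal T_N\otimes\C[P_1,P_2,\dots]\bigr)$ is a commutative subspace of $\B$ of dimension at least $b_N$ in weight $N\delta$. By Lemma \ref{lem:upper} (i) it is the whole of $\B$ for a dense set of $(v,s)$.
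\end{proof}

\section{Classical Hamiltonians}\label{sec:cl}

In this section $p=0$ and $v=1$. We realize $\n$ as $\mathfrak n_+\oplus u\g[u]$. Its Chevalley generators are now denoted by $e_i$, and the opposite ones by $f_i$. If $(\mathsf e,\mathsf h,\mathsf f)$ is the $\mathfrak{sl}_2$-triple of $\tilde\alpha$, then $e_0=u\mathsf f$ and $f_0=u^{-1}\mathsf e$. Let $\mathcal N$ be the pro-unipotent group of the completion of $\n$. Statements about $\mathcal N$-valued functions refer to each of its quotients by terms of large weight.

\subsection{A factorization problem}
Take disjoint closed discs in the $\zeta$-plane, and an $\mathcal N$-valued holomorphic function $\gamma_a$ near the boundary of each. There is a unique $g(\zeta)$, holomorphic outside the discs, such that $g(\infty)=1$ and $\gamma_a^{-1}g$ extends holomorphically to the $a$-th disc. It is found by induction on the weight by means of Cauchy integrals. So it depends continuously on the $\gamma_a$.

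A \emph{configuration} is a finite set of distinct points $w_a$ with labels $X_a\in\n$. Its solution is the function $g$ for small discs and $\gamma_a=\exp(X_a/(\zeta-w_a))$. We write
\[
g(\zeta)=1+\xi/\zeta+O(\zeta^{-2}),\qquad \xi=\xi(u)\in\prod_\gamma\n_\gamma .
\]
The part of a configuration which lies in a disc can be replaced by its own solution, taken as the datum $\gamma_a$ on the boundary.

\begin{lem}\label{lem:merge}
The solution of a configuration is continuous under the following degenerations.

(i) Two points with commuting labels $X,Y$ merge to one point with label $X+Y$.

(ii) Let $[X,Y]$ commute with $X$ and $Y$. As $\epsilon\to0$, the points $w+\epsilon^2$ and $w$ with labels $\epsilon X$ and $\epsilon Y$ merge to the point $w$ with label $[X,Y]$.
\end{lem}
\begin{proof}
If $[X,Y]$ commutes with $X$ and $Y$, the solution for two points $w,w'$ with labels $X,Y$ is
\[
\exp\Bigl(\frac X{\zeta-w}+\frac Y{\zeta-w'}+\frac{[X,Y]}{2(w-w')}\Bigl(\frac1{\zeta-w}+\frac1{\zeta-w'}\Bigr)\Bigr).
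\]
In both cases it has the stated limit on a circle around the two points.
\end{proof}

Let $B(\zeta;w_1,\dots,w_m)\in U(\n)$ be the part of $g$ which is linear in each label. Its residue at $\zeta=w_a$ is $X_a$ times the value at $\zeta=w_a$ of the function $B$ for the other points. Hence
\begin{equation}\label{B}
B(\zeta;w)=\sum_{\sigma\in\mathfrak S_m}
\frac{X_{\sigma1}\cdots X_{\sigma m}}{(\zeta-w_{\sigma1})(w_{\sigma1}-w_{\sigma2})\cdots(w_{\sigma(m-1)}-w_{\sigma m})}\,.
\end{equation}
This is the weight function of \cite{SV}. Its residue at $w_a=w_b$ is the function $B$ in which the two points are replaced by one with label $[X_a,X_b]$.

We call a configuration \emph{simple} if its labels have the form $\eta_ae_{i_a}$. Its weight is $\sum\alpha_{i_a}$. From now on we take $X_a=e_{i_a}$ in \eqref{B}. Then $B$ is regular at $w_a=w_b$ unless $c_{ab}=-1$. Splitting each point into several and using Lemma \ref{lem:merge} (i), we find that the solution of a simple configuration is
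\begin{equation}\label{gexp}
g(\zeta)=\sum_\bk B(\zeta;w^\bk)\prod_a\frac{\eta_a^{k_a}}{k_a!}\,.
\end{equation}

\begin{lem}\label{lem:class}
Let $\psi$ be a polynomial function on $\mathcal N$ of weight $N\delta$ such that $\psi(gg')=\psi(g'\kappa g\kappa^{-1})$. Then there exists $F\in\B_N(0,1,s)$ such that $D_n(F)=\psi(g(0))$. Here $g$ is the solution for the points $z_a$ with labels $-z_aY_ae_{i_a}$.
\end{lem}
\begin{proof}
We view $\psi$ as a functional on $U(\n)$. It satisfies $\psi(XX')=s^{\wt X}\psi(X'X)$. Put $F=\psi(W)$, where
\[
W(x)=\prod_a(-x_a)\cdot B(0;x)=\sum_\sigma e_{i_{\sigma1}}\cdots e_{i_{\sigma m}}\prod_{l=1}^{m-1}\frac{x_{\sigma(l+1)}}{x_{\sigma(l+1)}-x_{\sigma l}}\,.
\]
The formula for the residues shows that $F$ has the form \eqref{pole}. The iterated residue at a wheel contains the label $[e_i,[e_i,e_j]]=0$, which gives \eqref{wheel}. For $|x'|\ll|x''|$ the function $W$ tends to $W(x')W(x'')$, which gives \eqref{limits}. The formula for $D_n(F)$ follows from \eqref{Dcl} and \eqref{gexp}.
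\end{proof}

\subsection{Fusion}
Let $\mathcal X_n\subset\prod_\gamma\n_\gamma$ be the Zariski closure of the set of elements $\xi$ of simple configurations of weight $n\delta$. Let $\mathcal O\subset\g$ be the minimal nilpotent orbit, which has dimension $2h-2$. For $X\in\g$ let $X_+$ be its component in $\mathfrak n_+$.

\begin{prop}\label{prop:fusion}
For all $X_1,\dots,X_n\in\mathcal O$ and $u_1,\dots,u_n\in\C^\times$, the set $\mathcal X_n$ contains the expansion at $u=0$ of
\begin{equation}\label{lax}
\xi(u)=\sum_{j=1}^n\Bigl((X_j)_++\frac{u}{u_j-u}X_j\Bigr).
\end{equation}
\end{prop}
\begin{proof}
Let $\Lambda(w)=\lim_{\zeta\to\infty}\zeta B(\zeta;w)$. By \eqref{gexp}, $\xi=\sum_{\bk\neq0}\Lambda(w^\bk)\prod_a\eta_a^{k_a}/k_a!$.

Translate $n$ configurations of weight $\delta$ by $R,2R,\dots,nR$, and let $R\to\infty$. Each summand of $\Lambda$ which involves two different configurations is $O(R^{-1})$. By Cauchy's formula the same estimate for $\Lambda$ holds at repeated arguments. Therefore $\mathcal X_n\supset\mathcal X_1+\dots+\mathcal X_1$, and we may assume $n=1$.

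We identify $\prod_\gamma\n_\gamma$ with $\g((u))/(\mathfrak h+\mathfrak n_-+u^{-1}\g[u^{-1}])$. Then \eqref{lax} is the class of $X_1/(1-cu)$, where $c=u_1^{-1}$.

We first find one such class in $\mathcal X_1$. The root $\tilde\alpha$ is obtained from a simple root by steps $\beta\mapsto\beta+\alpha_i$ with $(\beta,\alpha_i)=-1$. Lemma \ref{lem:merge} (ii) applies to each step. So a point with label $\mathsf e$ is an iterated limit of simple configurations of weight $\tilde\alpha$. Since $\delta=\tilde\alpha+\alpha_0$, the set $\mathcal X_1$ contains the element $\xi$ of the two points $1$ and $0$ with labels $\mathsf e$ and $-cu\mathsf f$.

In the two dimensional representation of $\mathfrak{sl}_2$ the solution is $g=1+A/(\zeta-1)+A'/\zeta$, where
\[
A=\mathsf e(1+A'),\qquad A'=-cu\mathsf f(1-A).
\]
Solving these equations we obtain
\[
\xi=A+A'=\frac{\mathsf e-cu\mathsf f-cu\mathsf h}{1-cu}
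=\frac{\mathsf e-\mathsf f-\mathsf h}{1-cu}+\mathsf f+\mathsf h .
\]
The element $\mathsf e-\mathsf f-\mathsf h$ is nilpotent, so it is conjugate to $\mathsf e$ and lies in $\mathcal O$.

Next we show that $\mathcal X_1$ is stable under $\exp(t\operatorname{ad}f_i)$. For $m\ge2$ we have the Bethe vector identity, cf. \cite{FFR},
\begin{equation}\label{ffr}
[f_i,\Lambda(w)]=-\sum_{a:\,i_a=i}\ \sum_{b\ne a}\frac{c_{ab}}{w_a-w_b}\,\Lambda(w\setminus w_a).
\end{equation}
Indeed, the commutator replaces a letter $e_{i_a}$ by $-h_i$. Inserting $w_a$ between neighbors $w_b,w_{b'}$ multiplies the scalar factor by $(w_b-w_a)^{-1}+(w_a-w_{b'})^{-1}$, with one term omitted at an end of the word. The terms with $(w_a-w_b)^{-1}$ combine to give $[h_i,e_{i_b}]=c_{ab}e_{i_b}$.

At repeated arguments, the terms of \eqref{ffr} with two coinciding variables turn into derivatives. Summing over $\bk$, we obtain in the quotient space
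\[
[f_i,\xi]=\sum_{a:\,i_a=i}\eta_a\Bigl(\frac\partial{\partial w_a}-\sum_{b\ne a}\frac{c_{ab}\,\eta_b}{w_a-w_b}\frac\partial{\partial\eta_b}\Bigr)\xi .
\]
Therefore the ideal of $\mathcal X_1$ is stable under the derivation given by $\operatorname{ad}f_i$. Since $\operatorname{ad}f_i$ is nilpotent, the claim follows.

On the classes $X/(1-cu)$ the element $f_i$ acts through its value at $u=c^{-1}$. These values generate $\g$, so their one-parameter subgroups generate $\mathsf G$. Thus we obtain all $X_1\in\mathcal O$.
\end{proof}

\subsection{Independence}
We use the completeness of the Mishchenko--Fomenko algebras on the minimal orbit. It follows from the criterion of Bolsinov \cite{Bo} and the computation of the index of the centralizer in \cite{P}, see also \cite{PY}.

\begin{thm}[\cite{Bo}, \cite{P}, \cite{PY}]\label{thm:MF}
Let $\lambda_0\in\g$ be generic. The differentials of the functions $X\mapsto P(\lambda_0+tX)$ on $\mathcal O$, where $P\in\C[\g]^{\mathsf G}$ and $t\in\C$, span a space of dimension $\frac12\dim\mathcal O=h-1$ at a generic point.\qed
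\end{thm}

\begin{prop}\label{prop:indep}
There exist a regular $s$ and homogeneous elements $F_1,\dots,F_{nh}$ of $\B(0,1,s)$ such that $D_n(F_1),\dots,D_n(F_{nh})$ are algebraically independent.
\end{prop}
\begin{proof}
By the rank of a family of functions we mean the dimension of the span of their differentials at a generic point. After conjugation, we may take $\lambda_0$ in Theorem \ref{thm:MF} to be a regular element of $\mathfrak h$.

The functions $P(\lambda_0+X/(y-t))$ of $(y,X)\in\C\times\mathcal O$, for all $P$ and $t$, have rank $h$. Indeed, for the Killing form we get a constant plus $2(\lambda_0,X)/(y-t)$. A tangent vector which kills this for all $t$ has zero $y$-component, and Theorem \ref{thm:MF} applies to the rest.

Now consider \eqref{lax}. Put $\lambda=\lambda_0/\epsilon$, $u_j=j+\epsilon y_j$ and $u=j+\epsilon t$. The function $\epsilon(\lambda+\xi(u))$ is holomorphic at $\epsilon=0$, with value $\lambda_0+jX_j/(y_j-t)$. This depends only on $(y_j,X_j)$. Letting $j$ run from $1$ to $n$, we see that for small $\epsilon\neq0$ the functions $P(\lambda+\xi(u))$ of $(u_j,X_j)_{j=1}^n$, for all $P$ and $u$, have rank at least $nh$. Fix such a $\lambda$.

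These functions are rational in $u$. So their Taylor coefficients at $u=0$ also have rank at least $nh$. The space $\C[\g]^{\mathsf G}$ is spanned by traces of powers in finite dimensional $\g$-modules. By Proposition \ref{prop:fusion}, we can therefore choose $nh$ functions
\[
\varphi_k=[u^{N_k}]\Tr_{V_k}\bigl(\lambda+\xi(u)\bigr)^{l_k}
\]
which are algebraically independent on $\mathcal X_n$. Here $[u^N]$ denotes the coefficient of $u^N$. Then the $\varphi_k$ have rank $nh$ as functions of the coordinates $(w_a,\eta_a)$ of a simple configuration of weight $n\delta$.

Take a new small parameter $\varepsilon$, and set
\[
\kappa=\exp(\varepsilon\lambda),\qquad
\psi_k(g)=[u^{N_k}]\Tr_{V_k}(\kappa g-1)^{l_k}.
\]
For small $\varepsilon\ne0$ the corresponding $s$ is regular. The functions $\psi_k$ satisfy the hypothesis of Lemma \ref{lem:class}, and give elements $F_k\in\B_{N_k}(0,1,s)$.

Substitute $z_a=w_a-\varepsilon^{-1}$ and $Y_a=-\eta_a/z_a$. If $g$ is the solution for the points $w_a$ with labels $\eta_ae_{i_a}$, then by translation
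\[
D_n(F_k)=\psi_k\bigl(g(\varepsilon^{-1})\bigr)=\varepsilon^{l_k}\bigl(\varphi_k+O(\varepsilon)\bigr).
\]
Hence the $D_n(F_k)$ have rank $nh$ for small $\varepsilon\ne0$.
\end{proof}

\section{Main theorems}\label{sec:main}

\begin{thm}\label{main1}
For generic $(p,v,s)$, the Bethe algebra $\B(p,v,s)$ is commutative. It is a polynomial algebra with $r+1$ generators of each weight $N\delta$, $N\ge1$. The same holds for $p=0$ and generic $(v,s)$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:trig} and Corollary \ref{cor:lift}, there is a dense set of points of $\M$ at which $\B$ is commutative and $\dim\B_N=b_N$ for all $N$. Hence $b_N$ is the minimal value of $\dim\B_N$. Moreover, any two global sections which satisfy the wheel conditions commute identically.

Let $s$ be regular, and put $o=(0,1,s)$. By Lemma \ref{lem:upper} (i), we have $o\in\M_N$ for all $N$. The embedding in that lemma is then an isomorphism. So at $o$ the Bethe algebra is polynomial with $r+1$ generators of each weight $N\delta$.

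Extend these generators to global sections satisfying the wheel conditions. The $b_N$ monomials in them of weight $N\delta$ are linearly independent at $o$. Therefore they form a basis of $\B_N$ at a generic point of $\M$, and also at a generic point of the slice $p=0$.
\end{proof}

\begin{thm}\label{main2}
Let $n\ge1$, and let $(p,v,s)$ be generic. Then $D_n(\B(p,v,s))$ is a commutative algebra of difference operators in $nh$ variables, and it contains $nh$ algebraically independent operators. The same holds for $p=0$ and generic $(v,s)$.
\end{thm}
\begin{proof}
The commutativity follows from Theorem \ref{main1} and Lemma \ref{lem:D}.

Take $s$ and $F_1,\dots,F_{nh}$ from Proposition \ref{prop:indep}. As we have seen, $o=(0,1,s)$ lies in every $\M_N$. So the $F_k$ extend to global sections satisfying the wheel conditions. By Lemma \ref{lem:D}, the coefficients of any monomial in the operators $D_n(F_k)$ are meromorphic in the parameters, and for generic $z$ they are holomorphic at $o$.

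At $o$ any finite set of distinct monomials is linearly independent. This is expressed by the non-vanishing of a determinant formed from values of their coefficients at finitely many points $z$. Hence the set remains independent outside a proper analytic subset of $\M$, and outside a proper analytic subset of the slice $p=0$. There are countably many such finite sets, and the theorem follows.
\end{proof}

\end{document}
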